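\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\I}{{\rm I}}
\newcommand{\NF}{{\rm NF}}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Rm}{Rm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Almost nonpositive curvature on spheres]{On almost nonpositive curvature\\ and nonfocal metrics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sphere of dimension at least three carries smooth Riemannian metrics with sectional curvature less than $1$ and arbitrarily small diameter, and hence nonfocal metrics. This extends to all dimensions a theorem of Gromov on the three-sphere. We deduce that every closed manifold of dimension at least three carries locally $\CAT(1)$ metrics of arbitrarily small diameter.
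\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq 2$. Manifolds and Riemannian metrics are always of class $C^\infty$. Given a unit vector $v\in T_xM$, denote by $t_{cut}(x,v)$ the last time at which the geodesic $t\mapsto\exp_x(tv)$ is minimizing, and by $t_f(x,v)\in(0,\infty]$ its first conjugate time. The \emph{injectivity domain} and the \emph{nonfocal domain} at $x$ are
\begin{align*}
\I(x)&:=\bigl\{tv \,\big|\, |v|=1,\ 0\leq t<t_{cut}(x,v)\bigr\},\\
\NF(x)&:=\bigl\{tv \,\big|\, |v|=1,\ 0\leq t<t_{f}(x,v)\bigr\}.
\end{align*}
By Jacobi's theorem, the first set is contained in the second.

\begin{Def}
The metric $g$ is \emph{nonfocal} if $\overline{\I(x)}\subset\NF(x)$ for every $x\in M$, that is, if no minimizing geodesic joins two conjugate points.
\end{Def}

This hypothesis has played a large role in the regularity theory of optimal transport. Loeper and Villani \cite{LV} used it to derive the uniform convexity of injectivity domains from a strict Ma--Trudinger--Wang condition. Figalli, Gallou\"et and Rifford \cite{FGR} used it to derive their convexity from the weak condition. The recent preprint \cite{OAI} removes it from the latter result, and so settles a conjecture of Villani. We are concerned here with the hypothesis itself: which manifolds admit a nonfocal metric?

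In the usual examples, such as flat tori and real projective spaces, geodesics stop minimizing early because of the fundamental group. Two classical theorems suggest that this is necessary. On a two-sphere, every point has a conjugate cut point (Myers \cite{My}). On a simply connected manifold of even dimension and positive curvature, some point has one (Klingenberg \cite{Kl}). In the opposite direction, Weinstein \cite{We} constructed on every closed manifold other than $\Sph^2$ a metric for which $\overline{\I(x)}\subset\NF(x)$ at \emph{one} point $x$. To treat all points at once, we shall use a much stronger property.

\begin{Def}
A closed connected manifold is \emph{almost nonpositively curved} if, for every $\eps>0$, it carries a Riemannian metric with $\sec<1$ and $\diam<\eps$.
\end{Def}

After rescaling, this means that the diameter is $1$ and the sectional curvature is bounded above by an arbitrarily small positive number. If $\sec<1$ and $\diam<\eps$, then Rauch's comparison theorem gives
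\begin{equation}\label{eq:rauch}
t_{cut}(x,v)<\eps\qquad\mbox{and}\qquad t_f(x,v)\geq\pi
\end{equation}
for all unit vectors $v$. So such a metric is nonfocal as soon as $\eps\leq\pi$.

Manifolds of nonpositive curvature are aspherical. Gromov discovered that this fact is unstable; details of his construction were given by Buser and Gromoll.

\begin{Thm}[\cite{Gr,BG}]\label{thm:gromov}
The sphere $\Sph^3$ is almost nonpositively curved.
\end{Thm}

Bavard \cite{Ba} extended this to closed orientable three-manifolds, and products provide examples in higher dimensions. Our main result covers all spheres. Let $G_n\simeq(\Z/2)^{n+1}$ be the group generated by the coordinate reflections of $\Sph^n\subset\R^{n+1}$.

\begin{Thm}\label{thm:main}
For every $n\geq3$ and every $\eps>0$, the standard sphere $\Sph^n$ carries a $G_n$-invariant Riemannian metric with $\sec<1$ and $\diam<\eps$.
\end{Thm}

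Together with \eqref{eq:rauch} and the theorem of Myers, this answers our question for spheres.

\begin{Cor}
Let $n\geq 2$. Then $\Sph^n$ admits a nonfocal metric if and only if $n\neq2$.
\end{Cor}

Since $G_n$ contains the antipodal map, $\R P^n$ is also almost nonpositively curved for $n\geq3$. The symmetry has a more significant consequence (Theorem \ref{thm:cat}): \emph{every} closed connected smooth manifold of dimension at least three carries locally $\CAT(1)$ metrics of arbitrarily small diameter, which are Riemannian outside a subcomplex of codimension two. We also show that all Dehn fillings of hyperbolic manifolds with toral cusps are almost nonpositively curved, in every dimension and with no condition on the slopes (Theorem \ref{thm:dehn}).

We know of no earlier result covering spheres of all dimensions, or all manifolds as in Theorem \ref{thm:cat}. As far as we recall, Galaz-Garc\'{\i}a and Tuschmann have considered extensions of Gromov's construction beyond dimension three. We have not been able to check their statements, so we claim no priority for individual cases in low dimensions.

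The proof has three ingredients. The first is Gromov's idea of shortening a closed geodesic of a three-manifold by surgery in a thin tube. We need a version that changes neither the topology nor the curvature bound, and we prove it in full. This tool is three-dimensional, and on the products to which it applies the Gauss--Bonnet integrand vanishes. So the Euler characteristic of an even-dimensional sphere has to be carried by something else. The second ingredient supplies it: $\Sph^4$ contains five disjoint tori whose complement is hyperbolic, and a hyperbolic piece can be scaled down at no cost. This link was found by Ivan\v{s}i\'c \cite{Iv1,Iv2} and described by Martelli \cite{Ma}; we rebuild it from a right-angled polytope in order to keep track of its symmetries. The third ingredient is an induction from $n$ to $n+2$, for which the reflections are essential.

Section \ref{sec:prelim} contains the three-dimensional constructions. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the two results on general manifolds in Section \ref{sec:general}. Section \ref{sec:conclusion} states what remains open. The appendices contain an interpolation lemma and the identification of our four-dimensional model with the standard sphere.

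\section{Preliminary results}\label{sec:prelim}

The diameter of a submanifold always refers to its own length metric. A subset is \emph{$\eps$-dense} if every point is within distance $\eps$ of it. A metric is \emph{cylindrical} near a hypersurface $Z$ if it has the form $dt^2+g_Z$ there, with $g_Z$ independent of $t$. We use the following elementary facts.
\begin{enumerate}
\item[(a)] The condition $\sec<1$ passes to Riemannian products and to totally geodesic submanifolds. On compact sets it is open in the $C^2$ topology.
\item[(b)] If $f>0$ is convex and $g_0$ is flat, then $dr^2+f(r)^2g_0$ has $\sec\leq0$.
\item[(c)] A flat cone $dr^2+r^2d\theta^2$, $\theta\in\R/\Theta\Z$, of angle $\Theta>2\pi$ can be smoothed with nonpositive curvature. More precisely, for any $\delta>0$ the disc $\{r\leq\delta\}$ can be replaced by a smooth rotationally symmetric disc of radius at most $2\delta$, without change near its boundary.
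\end{enumerate}
For (c), take $\delta'>0$ small and use the metric $dr^2+f(r)^2d\theta^2$ on $-\delta'\leq r\leq\delta$, where $f$ is a convex smoothing of $\max\{r,\,2\pi(r+\delta')/\Theta\}$.

The next lemma is of a well-known type \cite{Gao,BaHa}. Its proof is recalled in Appendix \ref{app:interp}.

\begin{Lem}\label{lem:interp}
Let $Z$ be a closed submanifold in the interior of a compact Riemannian manifold $(M,g)$ with $\sec<1$. Let $g'$ be a metric with $\sec<1$, defined near $Z$, which has the same $1$-jet as $g$ at every point of $Z$. Then there is a cutoff function $\chi$, depending only on the distance to $Z$, equal to $1$ near $Z$ and supported in an arbitrarily small neighbourhood of $Z$, such that $(1-\chi)g+\chi g'$ has $\sec<1$.
\end{Lem}

\begin{Lem}\label{lem:cyl}
Let $(M,g)$ be closed with $\sec<1$. Let $\rho_1,\dots,\rho_k$ be commuting isometric involutions whose fixed sets $Z_1,\dots,Z_k$ are two-sided, pairwise transverse hypersurfaces. Then $g$ is a $C^0$ limit of invariant metrics with $\sec<1$ which are cylindrical near every $Z_i$.
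\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:cyl}]
The hypersurface $Z_j$ is totally geodesic. So in normal coordinates the metric $g'=dt^2+g|_{Z_j}$ has the same $1$-jet as $g$ along $Z_j$, and it has $\sec<1$ by (a). Apply Lemma \ref{lem:interp} for $j=1,\dots,k$ in turn. Each step preserves the symmetries and changes the metric as little as we wish in $C^0$. Suppose that before the $j$-th step the metric is cylindrical near $Z_i$, with $i<j$. Near $Z_i$, the involution $\rho_j$ acts trivially on the normal coordinate of $Z_i$, so $g'$ and $\chi$ do not depend on this coordinate. Hence the metric remains cylindrical near $Z_i$.
\end{proof}

We now introduce the discs which will carry the positive curvature. Fix a smooth nondecreasing function $\psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0<\eta<1/2$, the \emph{bulb} $B_\eta$ is the disc with metric
\[
dr^2+f(r)^2d\theta^2,\qquad 0\leq r\leq2\pi-\frac\eta2,\qquad f(r):=\int_0^r\psi\Bigl(\frac{2\pi-s}{\eta}\Bigr)\cos\frac s2\,ds,
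\]
where $\theta\in\R/2\pi\Z$. For $r\leq2\pi-2\eta$ this is the round sphere of radius $2$, and near the boundary it is cylindrical. The cosine is negative wherever the cutoff differs from $1$, so
\[
f\geq2\sin\frac r2\qquad\mbox{and}\qquad f''\geq-\frac12\sin\frac r2\geq-\frac f4.
\]
Thus $B_\eta$ has curvature at most $1/4$. The length of $\partial B_\eta$ is continuous in $\eta$ and tends to $0$ with $\eta$, so it takes all small positive values.

\begin{Lem}\label{lem:dense}
Let $\ell,\eps>0$. There is a rotationally symmetric disc $D$ of curvature less than $1$, cylindrical near its boundary and with boundary length $\ell$, whose double $S$ contains an $\eps$-dense closed geodesic (not necessarily simple).
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
Dilate a bulb by a factor at least $1$ so that its boundary has length $\ell=2\pi\varrho$. Let $D$ be this disc extended by a flat cylinder of height $w\geq0$. Fix $c\in(0,\varrho)$ small. A unit speed geodesic of $S$ with Clairaut constant $c$ oscillates between two parallels, each within $\eps/2$ of a pole. During one full oscillation its longitude increases by
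\[
\Phi(w)=\Phi(0)+\frac{4wc}{\varrho\sqrt{\varrho^2-c^2}}.
\]
Given an integer $k\geq1$, choose $w$ so that $\Phi(w)\equiv2\pi/k$ modulo $2\pi$. The geodesic is then closed, its image is invariant under the rotation of angle $2\pi/k$, and it meets every parallel between the two extreme ones. The maximal length of a parallel does not depend on $w$, so the geodesic is $\eps$-dense for $k$ large.
\end{proof}

The next lemma is our form of Gromov's surgery. By the \emph{meridian} of a solid torus we mean the isotopy class of an essential simple boundary curve which bounds a disc.

\begin{Lem}\label{lem:surgery}
Let $Y$ be a compact oriented Riemannian three-manifold with $\sec<1$, possibly with boundary or corners, and let $\gamma$ be a simple closed geodesic in its interior. Let $\eps>0$ be so small that the tube $W$ of radius $\eps$ about $\gamma$ is an embedded solid torus in the interior of $Y$, and let $m$ be its meridian. Then $W$ can be replaced by a Riemannian manifold $W'$ with $\sec<1$, without change near $\partial W$, in either of the following ways.
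\begin{enumerate}
\item[(i)] $W'$ is a solid torus with $\diam W'\leq5\eps$, whose meridian meets $m$ once.
\item[(ii)] $W'$ is diffeomorphic to $\partial W\times[0,1]$. The new boundary component $T$ is a flat torus, it is $\eps$-dense in $W'$, and the metric is cylindrical near it. Moreover $m$ is isotopic to a closed geodesic $h$ of $T$ with $\area(T)\leq\eps\,\length(h)$.
\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:surgery}]
Let $L$ be the length of $\gamma$. Use polar Fermi coordinates $(r,\theta,z)$ with respect to a parallel normal frame. Then $(\theta,z)$ is defined modulo the lattice generated by
\[
m=(2\pi,0),\qquad l=(\beta,L),
\]
where $\beta\in[0,2\pi)$ accounts for the holonomy. The flat metric $dr^2+r^2d\theta^2+dz^2$ has the same $1$-jet along $\gamma$ as the given one. By Lemma \ref{lem:interp}, we may assume that the two metrics agree for $r\leq\delta$, for some $\delta<\eps$. The radial lines still have unit speed.

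Let $N\geq 2$ be an integer and $a:=L/N$. Take a cutoff $\chi(r)$ equal to $1$ for $r\leq\delta/2$ and to $0$ near $r=\delta$. On $0<r\leq\delta$ consider the metric
\[
dr^2+r^2d\theta^2+\Bigl(dz+\frac{a\chi(r)}{2\pi}\Bigl(\frac\beta L\,dz-d\theta\Bigr)\Bigr)^2.
\]
On the compact region $\delta/2\leq r\leq\delta$ it converges smoothly to the flat metric as $N\to\infty$. Fix $N$ so large that $\sec<1$ there and $a\leq\eps$.

For $r\leq\delta/2$, set $\zeta:=z+\frac a{2\pi}\bigl(\frac\beta Lz-\theta\bigr)$. The metric becomes $dr^2+r^2d\theta^2+d\zeta^2$. In the coordinates $(\theta,\zeta)$ we have $l=(\beta,L)$, and the lattice has the basis
\[
m=(2\pi,-a),\qquad l+Nm=(\Theta,0),\qquad\mbox{where }\Theta:=\beta+2\pi N>2\pi.
\]
So this region is the quotient of $(\mbox{punctured flat cone of angle }\Theta)\times\R$ by the screw motion $m$.

For (i), smooth the cone by (c). We obtain a solid torus with meridian $l+Nm$, whose core has length $a$. Every point of $W'$ is within $2\eps$ of this core, so $\diam W'\leq5\eps$.

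For (ii), take $0<\varrho<\min\{\delta/4,\eps/\Theta\}$. On $0\leq r\leq\delta/2$ use the metric $dr^2+f(r)^2d\theta^2+d\zeta^2$, where $f$ is a convex smoothing of $\max\{r,\varrho\}$. It has $\sec\leq0$. The torus $T=\{r=0\}$ has area $\varrho\Theta a$, and its closed geodesics in the class $m$ have length at least $a$. Since $\varrho\Theta\leq\eps$, this proves (ii).
\end{proof}

Operation (i) makes $\gamma$ short but changes the topology. In the next proof we prepare a manifold in which this change cancels a handle.

\begin{Lem}\label{lem:fill}
Let $T$ be a flat two-torus and $h\subset T$ a simple closed geodesic with $\area(T)\leq\eps\,\length(h)$. Then $T$ bounds a Riemannian solid torus $V$ with meridian $h$, cylindrical near $T$, such that $\sec<1$ and $\diam V\leq11\eps$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:fill}]
Let $C$ be a circle of the same length as $h$, and set $b:=\area(T)/\length(h)\leq\eps$. There is a rotation $R$ of $C$ such that
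\[
T=C\times[0,b]\,\big/\,(x,b)\sim(Rx,0),
\]
with $h$ corresponding to $C$. Let $D$ be given by Lemma \ref{lem:dense}, with $\partial D=C$, and extend $R$ to $D$. Let $S=D\cup D'$ be the double, and let $\sigma:[0,1]\to S$ be an $\eps$-dense closed geodesic with $\sigma(0)$ in the interior of $D'$.

\subsection*{Step 1:} \textit{An auxiliary manifold.}

Consider the three Riemannian manifolds
\begin{align*}
V_1&:=D\times[0,2b]\,\big/\,(x,2b)\sim(Rx,0),\\
V_2&:=D'\times[b,2b]\,\big/\,(x,2b)\sim(x,b),\\
V_3&:=T\times[0,\eps].
\end{align*}
The torus $\partial V_1$ is the union of the annuli $C\times[0,b]$ and $C\times[b,2b]$. Glue the first to $T\times\{0\}$ and the second to $\partial V_2$, by the maps induced by the identity. Both gluings identify $(x,b)$ with $(Rx,0)$ in $\partial V_1$, so they are compatible.

The result is an orientable three-manifold with boundary $T\times\{\eps\}$. Its metric is smooth except along the circle $\Gamma=C\times\{b\}$. Around $\Gamma$ there are four wedges of angle $\pi$, arranged in a single cycle: two from $V_1$, one from $V_2$ and one from $V_3$. So a neighbourhood of $\Gamma$ is the product of $C$ with a flat cone of angle $4\pi$. Smooth this cone by (c) in a very small disc, and call the result $Y$. It has $\sec<1$.

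Before the smoothing, the manifold contains the Riemannian product $S\times(b,2b)$. The curve
\[
\gamma(t):=\bigl(\sigma(t),\,b+bt\bigr),\qquad 0\leq t\leq1,
\]
is a geodesic of this product, and it closes up smoothly in the interior of $V_2$. It is simple because its second coordinate increases. It avoids $\Gamma$, so it is a simple closed geodesic of $Y$ if the smoothing region is small enough. It meets the sphere $\Sigma:=S\times\{3b/2\}$ transversally and exactly once.

Every point of $V_3$ is within $\eps$ of $V_1$, and every point of $V_1$ is within $b$ of $S\times[b,2b]$. Every point of the latter set is within $\eps+b$ of $\gamma$. The smoothing increases distances by an arbitrarily small amount, so $\gamma$ is $5\eps$-dense in $Y$.

\subsection*{Step 2:} \textit{Surgery on $\gamma$.}

Apply Lemma \ref{lem:surgery}(i) to $\gamma$, in a tube of radius at most $\eps/5$, and call the result $V$. It has $\sec<1$. Every point of $V$ is within $5\eps$ of the new solid torus, so $\diam V\leq11\eps$. It remains to identify $V$.

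A regular neighbourhood $U$ of $\Sigma\cup\gamma$ is $\Sph^2\times\Sph^1$ minus a ball, with $\gamma=\{\mathrm{pt}\}\times\Sph^1$. The complement of a tube about $\gamma$ in $\Sph^2\times\Sph^1$ is a solid torus whose meridian is the meridian $m$ of the tube. Gluing in a solid torus whose meridian meets $m$ once produces $\Sph^3$. Thus the surgery replaces $U$ by a ball. Cutting $Y$ along $\Sigma$ and capping off with two balls also replaces $U$ by a ball. So $V$ is diffeomorphic, relative to its boundary, to the manifold $Y'$ obtained by cutting and capping.

The rotations of $C$ extend to a circle action on $Y$, which is free away from the two core circles of $V_1$ and $V_2$. The orbit space is a pair of pants, two of whose boundary circles are these fixed cores. The sphere $\Sigma$ lies over an arc joining these two circles. Extend the action by rotations of the two balls. The orbit space of $Y'$ is then an annulus, one boundary circle of which is the fixed set, and the action is free elsewhere. Hence $Y'$ is a solid torus whose meridian is an orbit, that is, $h$.
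\end{proof}

\begin{Prop}\label{prop:short}
In the situation of Lemma \ref{lem:surgery}, the metric can be modified on a compact subset of the interior of $W$ so that $\sec<1$ and $\diam W\leq13\eps$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Apply Lemma \ref{lem:surgery}(ii), and fill the new boundary torus by Lemma \ref{lem:fill}. The union $W'\cup V$ is a solid torus with meridian $m$ and diameter at most $13\eps$. A diffeomorphism between the boundaries of two solid tori which matches their meridians extends to the interiors. So there is a diffeomorphism $W\to W'\cup V$ which is the identity near $\partial W$, and we pull back the metric.
\end{proof}

The following consequence is what we shall use in higher dimensions.

\begin{Lem}\label{lem:bulb}
Let $\eta\leq\eps$, and let $J$ be a compact interval of positive length at most $\eps$. The product metric of $B_\eta\times J$ can be modified on a compact subset of the interior so that $\sec<1$ and the diameter is at most $12\eps$.
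\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:bulb}]
The zone $\{3\eta\leq r\leq2\pi-3\eta\}$ lies in the round part of $B_\eta$ and is $3\eta$-dense. Through each of its points passes a great circle contained in it, namely the one tangent to the parallel. So there are finitely many great circles $c_1,\dots,c_k$ in this zone whose union is $4\eps$-dense in $B_\eta$. Choose distinct points $z_1,\dots,z_k$ in the interior of $J$. The curves $\gamma_i:=c_i\times\{z_i\}$ are disjoint simple closed geodesics whose union is $5\eps$-dense. Any two great circles intersect, so any two of the $\gamma_i$ come within $\eps$ of each other. Therefore any two points of $B_\eta\times J$ are joined by a path whose part outside $\bigcup_i\gamma_i$ has length at most $11\eps$.

Apply Proposition \ref{prop:short} in disjoint tubes about the $\gamma_i$, so thin that their new diameters add up to at most $\eps$. For each tube in turn, replace the part of the path between its first entry and its last exit by a shortest path in the tube. The resulting path has length at most $12\eps$.
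\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first build a model of $\Sph^4$ made of one nonpositively curved piece and ten products of a bulb with a flat torus. Shrinking these pieces gives the cases $n=4$ and $n=3$ at once. The other dimensions follow by induction.

\subsection*{Step 1:} \textit{A model of the four-sphere.}

There is a right-angled polytope $P$ of finite volume in the hyperbolic space $\mathbb H^4$ which is combinatorially dual to the rectified $4$-simplex \cite{RT,PV}. Its combinatorics is as follows. The ten facets are labelled by the two-element subsets $ij$ of $\Z/5$. A family of facets has a common point in $\mathbb H^4$ if and only if their labels intersect pairwise. There are five ideal vertices, indexed by $k\in\Z/5$. The $k$-th one lies on the six facets whose labels do not contain $k$. Its horospherical section is a Euclidean rectangular box, in which opposite faces have disjoint labels.

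Give the facet $ij$ the \emph{colour} $c\in\Z/5$ defined by $2c=i+j$. Adjacent facets then have different colours. The box at the $k$-th ideal vertex is a product of intervals $J_k\times J_k'\times J_k''$, whose pairs of endpoints have the colours
\begin{equation}\label{eq:colours}
(k,k),\qquad(k-1,k+1),\qquad(k-2,k+2).
\end{equation}

Choose disjoint cusps of $P$. On each of them the metric is $dr^2+e^{-2r}g_0$, $r\geq0$, with $g_0$ flat. Replace $e^{-r}$ by a positive convex function which agrees with it near $r=0$ and is constant for $r\geq1$, and cut off the cusp at $r=2$. Call the resulting compact manifold with corners $\hat P$. Let $\rho_0,\dots,\rho_4$ be the standard generators of $G=(\Z/2)^5$, and set
\[
Q:=(\hat P\times G)/\sim,\qquad (x,g)\sim(x,g\rho_c)\quad\mbox{if $x$ lies on a facet of colour $c$}.
\]
All dihedral angles are right, and the modified cusp metrics are compatible with reflection in the faces of the boxes. So $Q$ is a compact connected Riemannian manifold on which $G$ acts by isometries. It has $\sec\leq0$ by (b), and it is cylindrical near its boundary.

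By \eqref{eq:colours}, $\partial Q$ has five components. The $k$-th one is a Riemannian product of circles $C_k\times C_k'\times C_k''$, made of two copies of $J_k$, four copies of $J_k'$ and four copies of $J_k''$ respectively. Each $\rho_c$ acts by a reflection on the circle in which the colour $c$ occurs, and trivially on the other two.

The two fixed points of $\rho_k$ divide $C_k$ into two arcs. Take the cylinder $C_k\times[0,1]$, identify these two points in $C_k\times\{1\}$, and attach a flat cylinder of height $1$ to each of the two resulting loops. This gives a flat pair of pants with one cone point, of angle $4\pi$, which we smooth by (c). We obtain a surface $\Pi_k$ of nonpositive curvature, cylindrical near its boundary. The reflection $\rho_k$ extends to an isometry of $\Pi_k$ which fixes an arc and exchanges the two new boundary circles. Set
\[
\hat Q:=Q\cup\bigcup_{k\in\Z/5}\Pi_k\times C_k'\times C_k''.
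\]
This compact connected $G$-manifold has $\sec\leq0$ and ten boundary components.

Now multiply all lengths in $\hat Q$ by a small factor $\lambda>0$; the curvature remains nonpositive. For each $k$, cap off the two free boundary circles of $\Pi_k$ by two copies of a bulb $B_{\eta_k}$ with the same boundary length. We choose the $\eta_k$ so that they tend to $0$ with $\lambda$. We obtain a closed Riemannian four-manifold
\[
X:=\hat Q\cup\bigcup_{k\in\Z/5}\bigl(B_{\eta_k}\sqcup B_{\eta_k}\bigr)\times C_k'\times C_k''
\]
with $\sec<1$. The group $G$ acts on it by isometries, with $\rho_k$ exchanging the two copies of $B_{\eta_k}$. The following lemma is proved in Appendix \ref{app:sphere}.

\begin{Lem}\label{lem:standard}
There is a diffeomorphism $X\to\Sph^4$ which conjugates $\rho_0,\dots,\rho_4$ to the five coordinate reflections.
\end{Lem}

\subsection*{Step 2:} \textit{The cases $n=4$ and $n=3$.}

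Let $\eps>0$. Choose $\lambda\leq\eps$ so small that all the $\eta_k$, and the lengths of all the circles $C_k'$ and $C_k''$, are at most $\eps$. For $k\neq0$, exchange the names of $C_k'$ and $C_k''$ if necessary, so that $\rho_0$ acts trivially on $C_k'$.

Apply Lemma \ref{lem:bulb} to $B_{\eta_k}\times J_k'$. The modification is supported in the interior, so it extends by reflection to a smooth metric on $B_{\eta_k}\times C_k'$, of diameter at most $48\eps$. Take the product with $C_k''$, and use the same metric on both copies. This defines a new $G$-invariant metric on $X$, which has $\sec<1$ by (a).

The connected manifold $X$ is now the union of $\hat Q$, which has diameter $O(\lambda)$, and of ten pieces of diameter at most $49\eps$. Hence $\diam X=O(\eps)$. By Lemma \ref{lem:standard}, the theorem holds for $n=4$.

Let $Z\subset X$ be the fixed set of $\rho_0$. By Lemma \ref{lem:standard} it is a standard three-sphere, on which $\rho_1,\dots,\rho_4$ act as the coordinate reflections. It is totally geodesic, so it has $\sec<1$. It misses the two pieces containing $B_{\eta_0}$, and it meets each of the other eight in two copies of $B_{\eta_k}\times C_k'$. Finally, $Z\cap\hat Q$ is a fixed compact manifold scaled by $\lambda$. So $Z$ is connected and is the union of a bounded number of compact connected pieces of diameter $O(\eps)$. Hence $\diam Z=O(\eps)$, and the theorem holds for $n=3$.

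\subsection*{Step 3:} \textit{If the theorem holds in dimension $n$, then it holds in dimension $n+2$.}

Take invariant metrics with $\sec<1$ and $\diam<\eps$ on $\Sph^n$ and on $\Sph^3$. By Lemma \ref{lem:cyl}, we may assume that they are cylindrical near the coordinate hyperspheres. Let $H^n$ and $H^3$ be the closed hemispheres on which the last coordinate is nonnegative. Folding a sphere onto a hemisphere preserves the lengths of curves, so $\diam H^n<\eps$ and $\diam H^3<\eps$. Consider
\[
M:=\bigl(H^n\times\partial H^3\bigr)\cup\bigl(\partial H^n\times H^3\bigr),
\]
with the product metric on each piece. Both pieces are cylindrical near their common boundary $\partial H^n\times\partial H^3$, so the metric is smooth. It has $\sec<1$ by (a).

The remaining $n+3$ reflections act on $M$ by isometries. The hemispheres are equivariantly diffeomorphic to the unit balls of $\R^n$ and $\R^3$. So the two pieces of $M$ correspond to the two parts $\{|x|\leq|y|\}$ and $\{|x|\geq|y|\}$ of the unit sphere of $\R^n\times\R^3$. By the uniqueness of equivariant collars, $M$ is equivariantly diffeomorphic to $\Sph^{n+2}$.

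Fix $(x_0,y_0)\in\partial H^n\times\partial H^3$. A point $(x,y)$ of the first piece is joined to $(x_0,y)$ inside $H^n\times\{y\}$, and then to $(x_0,y_0)$ inside $\{x_0\}\times H^3$, by a path of total length less than $2\eps$. The second piece is treated symmetrically. Thus $\diam M\leq4\eps$.

Steps 2 and 3 prove Theorem \ref{thm:main} for every $n\geq3$. \qed

\section{General versions of Theorem \ref{thm:main}}\label{sec:general}

A fundamental domain of $G_n$ is a simplex, so Theorem \ref{thm:main} provides small right-angled simplices with $\sec<1$. These can be inserted into any triangulation, as in the hyperbolization procedures of Gromov and of Davis and Januszkiewicz \cite{DJ}. Unlike those procedures, ours does not change the topology.

\begin{Thm}\label{thm:cat}
Let $M$ be a closed connected triangulated manifold of dimension $n\geq3$, for instance a smooth one. For every $\eps>0$, there is a locally $\CAT(1)$ length metric on $M$ which induces its topology and has diameter less than $\eps$. Outside the $(n-2)$-skeleton of the barycentric subdivision, it is a smooth Riemannian metric with $\sec<1$.
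\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm:cat}]
Take a metric on $\Sph^n$ as in Theorem \ref{thm:main}, of diameter less than $\eps'$. By Lemma \ref{lem:cyl}, assume that it is cylindrical near the coordinate hyperspheres. By folding, the simplex $\Delta^n:=\Sph^n\cap[0,\infty)^{n+1}$ has diameter less than $\eps'$. Its faces are totally geodesic. Near an interior point of a face $F$, it is the Riemannian product of $F$ with a Euclidean orthant.

Let $K$ be the barycentric subdivision of the triangulation. Label each vertex of $K$ by the dimension of the simplex of which it is the barycentre. This defines a map $K\to\Delta^n$ which is a homeomorphism on each $n$-simplex. Pull back the metric of $\Delta^n$ to each $n$-simplex, and give $M$ the resulting length metric. It is smooth across the open $(n-1)$-simplices. If $K$ has $\nu$ simplices of dimension $n$, then $\diam M\leq\nu\eps'$, which is less than $\eps$ for $\eps'$ small.

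Near an interior point of a simplex $F$ of $K$, the space $M$ is isometric to the product of $F$ with the Euclidean cone over the link of $F$. Here the link carries the piecewise spherical metric with all edges of length $\pi/2$. Since $K$ is a flag complex, so is the link. By Gromov's criterion the link is $\CAT(1)$, and by Berestovskii's theorem the cone is $\CAT(0)$ \cite[II.5.18 and II.3.14]{BH}. The interior of $F$ has $\sec<1$, so it is locally $\CAT(1)$. A product of $\CAT(1)$ spaces is $\CAT(1)$ \cite[Chapter II.1]{BH}, and the theorem follows.
\end{proof}

The construction of Section \ref{sec:proof} also gives smooth metrics on many other manifolds. The $2\pi$-theorem of Gromov and Thurston \cite{BlHo} produces negatively curved Dehn fillings when the slopes are long. For almost nonpositive curvature no such restriction is needed.

\begin{Thm}\label{thm:dehn}
Let $Q$ be a complete connected noncompact hyperbolic manifold of finite volume and dimension $n\geq3$, whose cusp sections are tori. Truncate the cusps, and attach a copy of $D^2\times\mathbb T^{n-2}$ to each boundary torus by an arbitrary affine diffeomorphism. Then the resulting closed manifold is almost nonpositively curved.
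\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm:dehn}]
In a cusp, write the metric as $dr^2+e^{-2r}g_0$. The attaching map identifies the cusp section with $C\times C'\times\mathbb T^{n-3}$, where $C$ is the circle to be filled. Let $g_1$ be a translation invariant metric for which this product is Riemannian. Join $g_0$ to $g_1$ by a smooth path $g_s$ of translation invariant metrics, constant for $s$ near $0$ and for $s\geq1$, and consider
\[
dr^2+e^{-2r}g_{r/\Lambda}.
\]
Near any level $r=r_0$, lift this metric to the universal cover and choose linear coordinates which are orthonormal for $e^{-2r_0}g_{r_0/\Lambda}$. It is then $O(1/\Lambda)$-close in $C^2$ to the hyperbolic metric, uniformly in $r_0$. So it has $\sec<0$ for $\Lambda$ large.

Beyond $r=\Lambda$, make the cusp cylindrical by (b) and cut it off. We get a compact manifold with $\sec\leq0$. Scale it down, and fill each boundary component with $B_\eta\times C'\times\mathbb T^{n-3}$, where $\partial B_\eta$ has the length of $C$. Finally apply Lemma \ref{lem:bulb} to the two halves of $B_\eta\times C'$. As in Step 2 of Section \ref{sec:proof}, the result has $\sec<1$, and its diameter is as small as we wish.
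\end{proof}

Every closed orientable three-manifold contains a knot with hyperbolic complement \cite{RMy}, so the case $n=3$ gives back the result of Bavard quoted in the introduction.

\section{Conclusion and perspectives}\label{sec:conclusion}

Nonfocality is compatible with the topology of every sphere except $\Sph^2$, even in the strong quantitative form \eqref{eq:rauch}. In particular, the positivity of the curvature cannot be dropped from Klingenberg's theorem in any even dimension $n\geq4$. Two questions are not settled here.

The first is whether every closed smooth manifold of dimension at least three is almost nonpositively curved. Theorem \ref{thm:cat} shows that no obstruction can come from the local $\CAT(1)$ inequality alone. However, we do not know how to smooth its metrics, and locally $\CAT(0)$ manifolds cannot always be smoothed \cite{DJL}.

The second is whether a simply connected nonfocal manifold can have nonnegative curvature, or satisfy the Ma--Trudinger--Wang condition, which implies nonnegative curvature. The metrics of Theorem \ref{thm:main} give no information on this. For small $\eps$, a manifold with $0\leq\sec<1$ and $\diam<\eps$ is almost flat, hence aspherical by \cite{Gr}. So our metrics have negative curvature somewhere, and the results of \cite{LV,FGR} do not apply to them.

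\appendix

\section{Interpolation between metrics with the same 1-jet}\label{app:interp}

\begin{proof}[Proof of Lemma \ref{lem:interp}]
Let $r$ be the $g$-distance to $Z$, and let $k:=g'-g$. On a fixed compact tubular neighbourhood of $Z$, both metrics have $\sec\leq1-c$ for some $c>0$. There we also have
\[
|k|\leq Ar^2,\qquad|\nabla k|\leq Ar,\qquad|\nabla^2r|\leq A/r,
\]
where $\nabla$ is the connection of $g$ and $A$ denotes various constants. Fix a smooth function $\phi:\R\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $\delta,\tau>0$ set $\chi:=\phi\bigl(\tau\log(r/\delta)\bigr)$. Then $\chi=1$ near $Z$, $\chi=0$ for $r\geq\delta$, and
\[
|\nabla\chi|\leq A\tau/r,\qquad|\nabla^2\chi|\leq A\tau/r^2.
\]
It follows that $\tilde g:=g+\chi k$ is $O(\delta)$-close to $g$ in $C^1$, and that $\nabla^2(\chi k)=\chi\nabla^2k+O(\tau)$. The curvature tensor is an affine function of the second derivatives of the metric, with coefficients depending smoothly on its $1$-jet. Hence, on $\{r\leq\delta\}$,
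\[
\Rm_{\tilde g}=(1-\chi)\Rm_g+\chi\Rm_{g'}+O(\tau+\delta).
\]
The three metrics differ there by $O(\delta^2)$, so $\sec_{\tilde g}\leq1-c+O(\tau+\delta)$. This is less than $1$ for $\tau$ and $\delta$ small.
\end{proof}

\section{The model is the standard four-sphere}\label{app:sphere}

\begin{proof}[Proof of Lemma \ref{lem:standard}]
The union of $\Pi_k$ and its two bulbs is a disc, which the fixed arc of $\rho_k$ cuts into two halves. Let $D_k$ be the half containing $J_k$. It is a disc with two corners, whose sides are $J_k$ and the fixed arc. We give this arc the colour $k$. Then $X$ is obtained by reflection from the manifold with corners
\[
\Delta:=\hat P\cup\bigcup_{k\in\Z/5}D_k\times J_k'\times J_k''.
\]
For $A\subset\Z/5$, let $\Delta_A$ be the set of points of $\Delta$ fixed by all $\rho_c$ with $c\in A$. It is empty when $|A|=5$.

\subsection*{Step 1:} \textit{If $|A|\leq4$, then $\Delta_A$ is a standard ball of dimension $4-|A|$, after rounding its corners.}

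The set $\Delta_A\cap\hat P$ is the disjoint union of the faces of $\hat P$ whose set of colours is $A$, and these are balls. For each $k$, let $F_k$ be the face of the square $J_k'\times J_k''$ whose set of colours is $A\setminus\{k\}$, if there is one. If there is none, the $k$-th piece does not meet $\Delta_A$.

If $k\notin A$, the $k$-th piece contributes $D_k\times F_k$. This is a ball attached along a ball in the boundary, and it does not change the diffeomorphism type. If $k\in A$, the piece contributes the product of $F_k$ with the fixed arc. This is a $1$-handle, joining two faces whose lists of facets differ only in the facet of colour $k$. So it suffices to check that the graph formed by the faces and these handles is a tree.

For $A=\emptyset$ there is one face and no handle. The affine group of $\Z/5$ respects the combinatorics and the colouring, and it acts transitively on the subsets of each cardinality. So we need only consider one set $A$ of each size. The facets of colour $0$ are $14$ and $23$, those of colour $1$ are $02$ and $34$, and those of colour $4$ are $03$ and $12$. Write a face as the list of facets containing it, and mark each handle with its index $k$. The complete graphs are
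\begin{align*}
A=\{0\}:&\qquad(14)\overset{0}{\longleftrightarrow}(23),\\
A=\{0,1\}:&\qquad(14,34)\overset{0}{\longleftrightarrow}(23,34)\overset{1}{\longleftrightarrow}(23,02),\\
A=\{0,1,4\}:&\qquad(23,34,03)\overset{1}{\longleftrightarrow}(23,02,03)\overset{4}{\longleftrightarrow}(23,02,12).
\end{align*}
In the last case there is no handle for $k=0$, because by \eqref{eq:colours} the colours $1$ and $4$ lie on opposite sides of the corresponding square. Finally, if $A$ is the complement of $\{k\}$, the only face is the vertex on the four facets whose labels contain $k$, and there is no handle. All these graphs are trees.

\subsection*{Step 2:} \textit{Construction of the diffeomorphism.}

We follow the usual argument for reflection orbifolds, see \cite{Da}. By Step 1, the faces of $\Delta$ are balls and have the same incidence relations as those of $\Delta^4=\Sph^4\cap[0,\infty)^5$. Using Lemma \ref{lem:cyl} on $X$ and on a round $\Sph^4$ of radius $2$, choose invariant metrics which are cylindrical near all the fixed hypersurfaces. They provide compatible collar coordinates $\Delta_A\times[0,\delta)^A$ near each face of $\Delta$, and likewise for $\Delta^4$.

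By induction on $d$, we construct a diffeomorphism between neighbourhoods of the $d$-skeleta of $\Delta$ and $\Delta^4$ which matches corresponding faces and preserves the collar coordinates. For $d=0$ it is given by these coordinates. Suppose it is defined near the boundary of a face of dimension $d\leq4$. Round the corners of this boundary and push it slightly into the face. We get a smooth $(d-1)$-sphere which bounds a standard ball, and the same is true of its image. For $d\leq4$, every diffeomorphism of $\Sph^{d-1}$ extends to the ball \cite{Sm,Ce}. So the map extends over the face, without change near its boundary. We then extend it to a neighbourhood of the face as a product in the collar coordinates.

For $d=4$ we obtain a diffeomorphism $\Delta\to\Delta^4$. Since it preserves the collar coordinates, its extension by reflection is a smooth equivariant diffeomorphism $X\to\Sph^4$.
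\end{proof}

\end{document}
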